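# Euclidean structures and subspaces of quotients of $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every infinite-dimensional subspace of a quotient of $L^p$, $1<p<\infty$, contains an isomorphic copy of $\ell^r$ for some $r$ between $p$ and $2$. This extends the theorem of Aldous from subspaces of $L^p$ to subquotients. We also show that normalized weakly null sequences in these spaces have symmetric subsequences, and we determine the mixed norm spaces to which all bounded operators on $L^p$ extend, a problem going back to Kwapień. The proofs represent the Euclidean structure of a subquotient by Hilbertian seminorms that depend concavely on a weight.

## Introduction

The subspaces of $L^p$ are well understood, largely because their elements are random variables. Operator theory, however, singles out a larger class. By a theorem of Kwapień [Kw72], every bounded operator on $L^p$ extends boundedly to $L^p(X)$ if and only if $X$ is isomorphic to a subspace of a quotient of $L^p$. We denote this class by $SQ_p$.

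An element of such a space is a coset of functions. It has no distribution, and its best representative depends on the linear combination in which it occurs. The probabilistic proofs of the following two facts therefore do not carry over to $SQ_p$:

1. Every infinite-dimensional subspace of $L^p$ contains some $\ell^r$ [KP62, Al81].
2. For $1\le s<r\le 2$ the space $\ell^r(\ell^s)$ does not embed in $L^1$ (see [RS88]).

In this paper we obtain counterparts of both. Our main result is Theorem 5.3:

> *Let $1<p<\infty$. Every infinite-dimensional $X\in SQ_p$ has a subspace isomorphic to $\ell^r$ for some $r$ between $p$ and $2$.*

In particular, Tsirelson's phenomenon [Ts74] does not occur in $SQ_p$, and every infinite-dimensional subspace of $L^1$ has a quotient isomorphic to some $\ell^r$. On the way we prove:

1. Every normalized weakly null sequence in $X\in SQ_p$ has a symmetric subsequence (Theorem 3.1).
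2. The space $\ell^{q_1}(\ell^{q_2}(\cdots\ell^{q_d}))$ belongs to $SQ_p$ if and only if the sequence $p,q_1,\dots,q_d,2$ is monotone (Theorem 3.2).

Our starting point is the idea of Kalton, Lorist and Weis [KLW23, Sections 1.3 and 2.3] that the Hahn–Banach theorem converts a Euclidean structure into a family of Hilbertian seminorms, and that on function spaces these are weighted $L^2$-norms. They use the seminorms to transfer operator theory from Hilbert spaces. We use them to study the space itself.

On a subquotient of $L^p$ the squared seminorm of a vector is a concave, increasing function of the weight. Concavity lets us replace a weight by its martingale maximal function. Monotonicity lets us combine many weights by taking their maximum. Together these show that vectors far apart in a sequence interact only through one common weight, and this replaces the conditional independence used by Aldous.

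### The history of the problem

For subspaces of $L^p$ the main theorem is due to Kadec and Pełczyński [KP62] when $p>2$, and to Aldous [Al81] when $p<2$. Krivine and Maurey [KM81] extended it to stable spaces. Subquotients of $\ell^p$ are covered by Johnson and Zippin [JZ72]. Odell [Od92] proved the existence of unconditional sequences in subquotients of $L^p$, and symmetric subsequences in $L^p$ itself are studied in [Gu86]. As far as we know, the existence of $\ell^r$-subspaces was open for subquotients of $L^p$ for every $p\ne2$.

The question about mixed norms goes back to [Kw72, Problem 2]. Amenta, Lorist and Veraar [ALV19, Section 3] record the sufficiency of monotonicity for $d=2$ and describe most remaining cases as open; see also [DLOT17, Corollary 1.44].

Several ingredients below have classical models:

- The passage to weights originates in Maurey's factorization theory [Ma74].
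- Lemma 4.1 is an approximate eigenvector construction in the spirit of [LT71, Kr76, Le81].
- Our types, and the stabilization in Proposition 5.1, are modelled on [KM81]. We do not claim that subquotients are stable, and our copies of $\ell^r$ are isomorphic rather than almost isometric.

### Structure of the paper

Section 1 represents unconditional sequences in $SQ_p$ by concave functions of a weight. Section 2 proves a comparison theorem for these functions, and Section 3 gives its first applications. In Section 4 we construct almost homogeneous blocks, and in Section 5 we prove the main theorem.

### Notation and conventions

All spaces are real and all subspaces are closed. A space in $SQ_p$ is isomorphic to $E/F$ with $F\subseteq E\subseteq L^p(\mu)$, and if it is separable we may take $L^p(0,1)$. The class $SQ_p$ is closed under subspaces and quotients, and duality maps it onto $SQ_{p'}$.

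Given $t\in(1,\infty)$, we write $\mathcal P$ for the positive cone of $L^t(0,1)$ and $\|\cdot\|$ for the $L^t$-norm. A *vector* is a non-zero, finitely supported sequence of non-negative numbers. A *block sequence* is a sequence of vectors with successive supports. The symbols $\lesssim$ and $\simeq$ denote inequality and equivalence up to constants.

## 1. Hilbertian seminorms on subquotients

We first describe the Euclidean structure of a subquotient by weights. We then isolate the properties of this description that will be needed later.

**Proposition 1.1.** *Let $2<p<\infty$, $t=p/(p-2)$ and $X=E/F$ with $F\subseteq E\subseteq L^p(0,1)$. For $w\in\mathcal P$ define the Hilbertian seminorm*
$$\|x\|_w:=\inf_{f\in x}\Big(\int_0^1|f|^2w\Big)^{1/2}.$$
*Then for $x_1,\dots,x_n\in X$ and independent random signs $\epsilon_k$,*
$$\sup_{\|w\|\le1}\sum_k\|x_k\|_w^2=\inf_{f_k\in x_k}\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_{L^p}^2\simeq\Big(\mathbb E\Big\|\sum_k\epsilon_kx_k\Big\|_X^p\Big)^{2/p}.$$

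*Proof.* The expression $\int\sum_k|f_k|^2w$ is convex in $(f_k)$. It is linear and weakly continuous in $w$, which ranges over a weakly compact convex set. The equality follows from the minimax theorem [Fa53] and the duality of $L^{p/2}$ and $L^t$.

Khintchine's inequality gives "$\gtrsim$". Conversely, for each choice of signs pick a representative $g(\epsilon)$ of $\sum_k\epsilon_kx_k$ of at most twice the minimal norm. Then $f_k:=\mathbb E(\epsilon_kg)$ represents $x_k$. By Bessel's inequality, $\sum_k|f_k|^2\le(\mathbb E|g|^p)^{2/p}$ pointwise, which gives "$\lesssim$". ∎

### Systems of gauges

**Definition 1.2.** A *gauge* is a concave, positively homogeneous function $c\colon\mathcal P\to[0,\infty)$ such that
$$0<|c|:=\sup_{\|w\|\le1}c(w)<\infty.$$
A *system* consists of $t\in(1,\infty)$, a non-zero number $\beta\le1$ and a sequence of gauges $(c_k)_{k\ge1}$. For a vector $z$ we put
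$$c_z:=\Big(\sum_kz_kc_k^\beta\Big)^{1/\beta},\qquad N(z):=|c_z|^\beta.$$
We call $z$ *normalized* if $N(z)=1$.

Gauges are superadditive and hence increasing. For $\beta\le1$, power means are increasing, concave and bounded by arithmetic means. Thus $c_z$ is again a gauge, and $N$ is increasing and homogeneous of degree one. Note that $N(z)$ is the supremum of $\sum_kz_kc_k(w)^\beta$ over $\|w\|\le1$ if $\beta>0$, and its infimum if $\beta<0$.

**Proposition 1.3.** *Let $1<p<\infty$, $p\neq2$, and let $X\in SQ_p$ have a normalized unconditional basis $(e_k)$. There is a system with $t=p/|p-2|$ and $\beta=\operatorname{sgn}(p-2)$ such that*
$$\Big\|\sum_ka_ke_k\Big\|_X^2\simeq N\big((a_k^2)\big).$$

*Proof.* For $p>2$ take $c_k(w)=\|e_k\|_w^2$ and apply Proposition 1.1.

For $p<2$ let $c_k$ be the gauges obtained in this way from the dual basis of $X^*\in SQ_{p'}$. They are infima of continuous linear functionals and hence weakly upper semicontinuous. So for each $n$ the set
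$$\mathcal K=\{\mu\in\mathbb R_+^n:\text{ there is }w\in\mathcal P\text{ with }\|w\|\le1\text{ and }\mu_k\le c_k(w)\text{ for all }k\le n\}$$
is convex and compact. By duality and the minimax theorem,
$$\Big\|\sum_{k\le n}a_ke_k\Big\|_X^2\simeq\sup_{b\in\mathbb R^n}\inf_{\mu\in\mathcal K}\sum_k(2a_kb_k-b_k^2\mu_k)=\inf_{\mu\in\mathcal K}\sum_k\frac{a_k^2}{\mu_k}=N\big((a_k^2)\big).\qquad∎$$

## 2. Types and the comparison theorem

Throughout this section we fix a system. We will compare $N$ with a model in which all coordinates share one weight and each coordinate may add a private weight of its own.

### Maximal functions

Let $E_l$ be the conditional expectation onto the $\sigma$-algebra $\mathcal F_l$ generated by the dyadic intervals of length $2^{-l}$. For $h\in\mathcal P$ put
$$M_{l,l'}h=\max_{l\le j\le l'}E_jh,\qquad M_lh=\sup_{j\ge l}E_jh.$$
By Doob's inequality and martingale convergence,
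$$\|M_0h\|\le t'\|h\|,\qquad M_lh\ge h,\qquad \lim_{l\to\infty}\|M_lh-h\|=0.\tag{2.1}$$

Let $\|h\|\le1$, $l_0\le\dots\le l_n$ and $d_i=E_{l_i}h-E_{l_{i-1}}h$. Doob's inequality gives $\|M_{l_{i-1},l_i}h\|\le1+t'\|d_i\|$. Burkholder's square function inequality gives $\sum_i\|d_i\|^q\lesssim1$ with $q=\max\{t,2\}$. Hence, with $C$ depending only on $t$,
$$\frac1n\sum_{i=1}^n\max\{\|M_{l_{i-1},l_i}h\|,1\}\le1+Cn^{-1/q}.\tag{2.2}$$

### Types and models

For a gauge $c$, $h\in\mathcal P$ and $\lambda>0$, define
$$\widehat c(h,\lambda):=\sup\{c(h+u):u\in\mathcal P,\ \|u\|\le\lambda\}.$$
If $|c|=1$, then $\varphi=\widehat c$ is concave, increasing and homogeneous of degree one in $(h,\lambda)$. It satisfies
$$\lambda\le\varphi(h,\lambda)\le\|h\|+\lambda,\tag{2.3}$$
$$\varphi(h+u,\lambda)\le\varphi(h,\lambda+\|u\|)\le(1+\|u\|/\lambda)\,\varphi(h,\lambda),\qquad u\in\mathcal P.\tag{2.4}$$
These functions are therefore locally equi-Lipschitz. Since $\mathcal P$ is separable, every normalized block sequence has a subsequence $(y_m)$ for which $\widehat c_{y_m}$ converges uniformly on compact sets. We call the limit a *type*, and say that $(y_m)$ *generates* it. Types inherit all the properties just listed.

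The *model* of a sequence of types $(\varphi_k)$ assigns to a vector $z$ the function
$$\Phi_z(h,\lambda):=\sup\Big\{\Big(\sum_kz_k\varphi_k(h,\lambda_k)^\beta\Big)^{1/\beta}:\lambda_k>0,\ \|(\lambda_k)\|_{\ell^t}\le\lambda\Big\}.$$
We put $|\Phi_z|:=\sup_{\|h\|\le1}\Phi_z(h,1)$. The function $\Phi_z$ is concave, increasing and homogeneous of degree one in $(h,\lambda)$. Its power $\Phi_z^\beta$ is increasing and homogeneous of degree one in $z$. For disjointly supported vectors $z^{(i)}$,
$$\Phi_{\sum_i\alpha_iz^{(i)}}(h,\lambda)=\sup_{\|(\lambda_i)\|_{\ell^t}\le\lambda}\Big(\sum_i\alpha_i\Phi_{z^{(i)}}(h,\lambda_i)^\beta\Big)^{1/\beta}.\tag{2.5}$$

If all $\varphi_k$ equal $\varphi$, we speak of the *model of $\varphi$*. In that case $\Phi_z$ is invariant under rearrangements of $z$. If moreover $z$ is a sum of $n$ disjoint copies of $\zeta$, then (2.5) and concavity give
$$\Phi_z(h,\lambda)=n^{1/\beta}\,\Phi_\zeta(h,n^{-1/t}\lambda).\tag{2.6}$$

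### The comparison theorem

The next lemma shows that a type depends, approximately, on only finitely many dyadic levels of a weight.

**Lemma 2.1.** *Let $\varphi$ be a type, or let $\varphi=\widehat c$ with $|c|=1$. Given $K,\varepsilon>0$ and $l\ge0$, there is an $l'>l$ such that*
$$\varphi(h,\lambda)\le(1+\varepsilon)\max_{l\le j\le l'}\varphi(E_jh,\lambda)\qquad\text{whenever }\|h\|\le K\lambda.$$

*Proof.* By homogeneity we may take $\lambda=1$. Suppose that for every $l'$ some $h_{l'}$ violates the inequality. Along a subsequence, $h_{l'}$ converges weakly to some $h\in\mathcal P$, and then $E_jh_{l'}\to E_jh$ in norm for each $j$.

The function $\varphi(\cdot,1)$ is concave and continuous, so it is weakly upper semicontinuous. Therefore $\varphi(h,1)\ge(1+\varepsilon)\varphi(E_jh,1)$ for all $j\ge l$. Letting $j\to\infty$ contradicts $1\le\varphi(h,1)<\infty$. ∎

**Theorem 2.2.** *For each $k\geq1$ let $\varphi_k$ be a type, generated by a given normalized block sequence. One can select $x_k$ from the $k$-th sequence, with successive supports, and integers $0=l_0<l_1<\cdots$, with the following property.*

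*Let $z$ be a vector with $a=\min\operatorname{supp}z$ and $b=\max\operatorname{supp}z$. Put $x(z)=\sum_kz_kx_k$ and $M^z=M_{l_{a-1},l_b}$. Then for $0\neq h\in\mathcal P$, $\lambda>0$ and $0<\eta\le1$,*
$$c_{x(z)}(h)\le(1+\eta)(1+2^{-a})\,\Phi_z\big(M^zh,\,C_\eta\|h\|\big),\tag{2.7}$$
$$\Phi_z(h,\lambda)\le(1+2^{-a})\,\widehat c_{x(z)}\big(M^zh,\,\lambda+2^{1-a}\|h\|\big),\tag{2.8}$$
*where $C_\eta$ depends only on $\eta$ and $t$. In particular $|c_{x(z)}|\simeq|\Phi_z|$, with constants depending only on $t$.*

*Proof.* **Step 1: the selection.** Take $\varepsilon_k>0$ with $(1+\varepsilon_k)^2\le1+2^{-k}$. Suppose that $l_{k-1}$ and $x_{k-1}$ have been chosen. We make three choices.

- Apply Lemma 2.1 to $\varphi_k$, with $K=2^k$, $\varepsilon=\varepsilon_k$ and $l=l_{k-1}$. This gives $l_k'$.
- Choose $x_k$ after $x_{k-1}$ so that $\widehat c_{x_k}(g,\mu)$ and $\varphi_k(g,\mu)$ agree within a factor $1+\varepsilon_k$ for all $\mathcal F_{l_k'}$-measurable $g\in\mathcal P$ with $\|g\|\le 2^{k+1}t'\mu$. This is possible by homogeneity and compactness.
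- Apply Lemma 2.1 to $\widehat c_{x_k}$, with the same $K$, $\varepsilon$ and $l$. This gives $l_k$, which we may take larger than $l_k'$.

**Step 2: proof of (2.8).** Let $\|(\lambda_k)\|_{\ell^t}\le\lambda$ and put $\mu_k=\lambda_k+2^{-k}\|h\|$. For $a\le k\le b$, the first two choices give
$$\varphi_k(h,\lambda_k)\le\varphi_k(h,\mu_k)\le(1+2^{-k})\,\widehat c_{x_k}(M^zh,\mu_k).$$
If $u_k\in\mathcal P$ and $\|u_k\|\le\mu_k$, then $u=\max_ku_k$ satisfies
$$\|u\|\le\|(\mu_k)\|_{\ell^t}\le\lambda+2^{1-a}\|h\|,\qquad c_{x_k}(M^zh+u_k)\le c_{x_k}(M^zh+u).$$
Taking power means and suprema proves (2.8).

**Step 3: proof of (2.7).** Put $H_k=M_{l_{a-1},l_k}h$ for $a-1\le k\le b$. For $a\le k\le b$ put
$$u_k=H_k\mathbf 1_{\{H_k>(1+\eta)H_{k-1}\}}.$$
At each point the non-zero values of $u_k$ increase geometrically and are bounded by $M^zh$. Hence
$$\sum_ku_k^t\le\big(1-(1+\eta)^{-t}\big)^{-1}(M^zh)^t.$$
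By (2.1), the numbers $\lambda_k=2^{-k}\|h\|+\|u_k\|$ therefore satisfy $\|(\lambda_k)\|_{\ell^t}\le C_\eta\|h\|$.

We have $H_k\le(1+\eta)H_{k-1}+u_k$, and $H_{k-1}$ is $\mathcal F_{l_{k-1}}$-measurable. Using the third choice, then (2.4), and then the second choice, we obtain
$$\begin{aligned}c_{x_k}(h)&\le(1+\varepsilon_k)\,\widehat c_{x_k}(H_k,2^{-k}\|h\|)\\&\le(1+\varepsilon_k)\,\widehat c_{x_k}\big((1+\eta)H_{k-1},\lambda_k\big)\\&\le(1+2^{-k})(1+\eta)\,\varphi_k(M^zh,\lambda_k).\end{aligned}$$
Taking power means proves (2.7). The final assertion follows from (2.1) and homogeneity. ∎

## 3. Symmetric subsequences and mixed norm spaces

We now give two direct applications of Theorem 2.2. The first uses a theorem of Odell [Od92]: *in a quotient of a Banach space with a shrinking unconditional basis, every normalized weakly null sequence has an unconditional subsequence.* By means of the Haar basis, this applies to all separable spaces in $SQ_p$.

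**Theorem 3.1.** *Let $1<p<\infty$. Every normalized weakly null sequence in $X\in SQ_p$ has a subsequence that is a symmetric basic sequence.*

*Proof.* The case $p=2$ is clear. Otherwise, pass to an unconditional subsequence and apply Proposition 1.3 to its closed span. Normalized multiples of a further subsequence generate a type $\varphi$. Apply Theorem 2.2 with $\varphi_k=\varphi$ for all $k$. The conclusion follows because $|\Phi_z|$ is invariant under rearrangements. ∎

**Theorem 3.2.** *Let $p,q_1,\dots,q_d\in(1,\infty)$ and $X=\ell^{q_1}(\ell^{q_2}(\cdots\ell^{q_d}))$. The following are equivalent:*

1. *For every bounded operator $T$ on $L^p(0,1)$, the operator $T\otimes I_X$ is bounded on $L^p(0,1;X)$.*
2. *$X\in SQ_p$.*
3. *$p\le q_1\le\dots\le q_d\le2$ or $2\le q_d\le\dots\le q_1\le p$.*

*Proof.* The equivalence of (1) and (2) is Kwapień's theorem [Kw72].

The implication (3)⇒(2) is known and follows by induction on $d$. Indeed, $SQ_q$ is closed under $\ell^q$-sums. For $q$ between $p$ and $2$, the space $L^q$ is a subspace or a quotient of $L^p$, so $SQ_q\subseteq SQ_p$.

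For (2)⇒(3) we may assume $p>2$, by duality and because $p=2$ is trivial. Type and cotype give $2\le q_i\le p$. It remains to show that $\ell^r(\ell^s)\in SQ_p$ implies $s\le r$.

Apply Proposition 1.3 to an enumeration of the unit vectors $e_{ij}$ of $\ell^r(\ell^s)$, so that $\beta=1$. For each $i$, normalized multiples of a subsequence of $(e_{ij})_j$ generate a type $\varphi_i$. Theorem 2.2 for the constant sequence $\varphi_i$, together with (2.6), gives
$$n\sup_{\|h\|\le1}\varphi_i(h,n^{-1/t})\lesssim n^{2/s},$$
uniformly in $i$ and $n$.

Next apply Theorem 2.2 to the sequence $(\varphi_i)_{i\ge1}$. This selects one vector from each row. By (2.4) and Hölder's inequality,
$$n^{2/r}\lesssim\sup_{\|h\|\le1,\ \|(\lambda_i)\|_{\ell^t}\le1}\ \sum_{i=1}^n(1+n^{1/t}\lambda_i)\,\varphi_i(h,n^{-1/t})\lesssim n^{2/s}.$$
Hence $s\le r$. ∎

## 4. Almost homogeneous blocks

A symmetric basis alone does not produce an $\ell^r$-subspace [FJ74], so we have to examine the model more closely. We will find vectors for which $\Phi_z(h,\lambda)$ behaves like a power of $\lambda$, simultaneously for all relevant $h$.

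Let $\varphi$ be a type and let $\Phi$ be its model. Let $B_0,B_1,\dots$ be disjointly supported vectors, with $B_j$ consisting of $2^j$ ones. Put
$$\kappa:=\limsup_{j\to\infty}\frac1j\log_2|\Phi_{B_j}|^\beta.$$
By (2.3) and (2.6) we have $\kappa=1-\theta\beta/t$ for some $\theta\in[0,1]$. We call $\theta$ the *exponent* and $\kappa$ the *growth rate* of $\varphi$. Note that $\kappa>0$.

**Lemma 4.1.** *Let $\varphi$ have exponent $\theta$, let $0<\varepsilon<1$ and let $K\ge6/\varepsilon$. There are a vector $\zeta$ with $|\Phi_\zeta|=1$ and a $v\in\mathcal P$ with $\|v\|\le\varepsilon$ such that, with $A=2^\theta(1+\varepsilon)$,*
$$A^{-1}\le\frac{\Phi_\zeta(h,\lambda)}{\lambda^\theta\,\Phi_\zeta(h,1)}\le A,\qquad\Phi_\zeta(h,1)\ge\frac{\varepsilon^{1-\theta}}{48}$$
*whenever $h\ge v$, $\|h\|\le K$ and $K^{-1}\le\lambda\le K$.*

*Proof.* Enlarging $K$, we may assume that $K=2^{L/(2t)}$ with $L$ even. For $0<\eta<\frac12$ and $L\le j_0\le J$ put $\gamma_j=2^{-\kappa j-\eta|j-j_0|}$. Define
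$$\zeta_l=\sum_{j=l}^{J+l}\gamma_jB_j\quad(0\le l\le L),\qquad\zeta^-=\sum_{j=L}^J\gamma_jB_j,\qquad e=\sum_{j<L}\gamma_jB_j+\sum_{j=J+1}^{J+L}\gamma_jB_j.$$
Then $\zeta^-\le\zeta_l\le\zeta^-+e$.

**Step 1.** We claim that, for fixed $\eta$, the ratio $\rho=|\Phi_e|^\beta/|\Phi_{\zeta^-}|^\beta$ can be made arbitrarily small.

For disjointly supported $z$ and $z'$ we have
$$|\Phi_{z+z'}|^\beta\le2^{|\beta|}\big(|\Phi_z|^\beta+|\Phi_{z'}|^\beta\big).$$
For $\beta>0$ this is immediate from (2.5). For $\beta<0$, use (2.5) with $\lambda_1=\lambda_2=\frac12$ and the average of two nearly optimal weights. Consequently
$$|\Phi_e|^\beta\le2^{|\beta|}\Big(2^{-\eta(j_0-L)}|\Phi_{B_L}|^\beta+2^{-\kappa J-\eta(J-j_0)}|\Phi_{B_{J+L+1}}|^\beta\Big).$$
The second term tends to zero as $J\to\infty$, by the definition of $\kappa$. On the other hand,
$$|\Phi_{\zeta^-}|^\beta\ge2^{-\kappa j_0}|\Phi_{B_{j_0}}|^\beta\ge2^{-\eta j_0/2}$$
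for infinitely many $j_0$. Choosing first $j_0$ and then $J$ proves the claim.

**Step 2.** Choose $h_0,h_1,h_2\in\mathcal P$ of norm at most one that attain at least half of $|\Phi_{\zeta_0}|$, $|\Phi_{\zeta^-}|$ and $|\Phi_e|$, respectively. Put $v=\frac\varepsilon3(h_0+h_1+h_2)$, and let $h\ge v$ with $\|h\|\le K$.

For $z\in\{\zeta^-,e\}$ and $\eta K\le\lambda\le K$, monotonicity and homogeneity give
$$\min\{\varepsilon/6,\eta/2\}\le\Phi_z(h,\lambda)/|\Phi_z|\le K.$$
We apply (2.5) to $\zeta^-+e$. If $\beta>0$, we bound both $\lambda_i$ by $K$. If $\beta<0$, we take $\lambda_1=(1-\eta)K$ and $\lambda_2=\eta K$. In either case
$$\Phi_{\zeta^-}(h,K)^\beta\le\Phi_{\zeta_l}(h,K)^\beta\le\big((1-\eta)^{-|\beta|}+C\rho\big)\Phi_{\zeta^-}(h,K)^\beta,\tag{4.1}$$
where $C$ depends only on $\varepsilon$, $\eta$, $K$ and $\beta$.

**Step 3.** The sum of $2^l$ disjoint copies of $\zeta_0$ is a rearrangement of $\sum_{j=0}^J\gamma_jB_{j+l}$. This vector agrees with $2^{\kappa l}\zeta_l$ within a factor $2^{\eta L}$ in each coordinate. By (2.6) and (4.1), if first $\eta$ and then $\rho$ is small enough, the quotients
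$$\frac{\Phi_{\zeta_0}(h,2^{-l/t}K)}{2^{-\theta l/t}\,\Phi_{\zeta_0}(h,K)},\qquad0\le l\le L,$$
lie within a factor $(1+\varepsilon)^{1/2}$ of one.

The points $2^{-l/t}K$ run from $K$ to $K^{-1}$ and include $1$. Let $\zeta$ be the multiple of $\zeta_0$ with $|\Phi_\zeta|=1$. Monotonicity in $\lambda$ now gives the first assertion.

Finally, $h\ge s(h_0+v)$ with $s=\varepsilon/6$. Hence, by the first assertion,
$$\Phi_\zeta(h,1)\ge s\,\Phi_\zeta(h_0+v,1/s)\ge\frac{s^{1-\theta}}{2A}\ge\frac{\varepsilon^{1-\theta}}{48}.\qquad∎$$

## 5. The existence of $\ell^r$-subspaces

We first treat systems in which all types have exponent zero. The general case will be reduced to this one by factoring out the largest exponent.

### Systems of exponent zero

**Proposition 5.1.** *If every type of a system has exponent zero, then there is a normalized block sequence $(y_j)$ with*
$$N\Big(\sum_j\alpha_jy_j\Big)\simeq\sum_j\alpha_j$$
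*for all vectors $\alpha$.*

*Proof.* It suffices to find a normalized block sequence and a single $w\in\mathcal P$ with $\inf_jc_{y_j}(w)>0$. Indeed, $|c_{\sum\alpha_jy_j}|$ is then bounded above and below by multiples of $(\sum_j\alpha_j)^{1/\beta}$.

**Step 1: stabilization.** For a block sequence $Y$, let $F_Y(h,\lambda)$ be the upper limit of $\widehat c_y(h,\lambda)$ over normalized positive combinations $y$ of $Y$, as $\min\operatorname{supp}y\to\infty$. The function $F_Y$ is increasing and homogeneous, and it satisfies (2.3) and (2.4). So it is continuous. Passing to a block sequence of $Y$ can only decrease it.

Enumerate the triples $(h,\lambda,s)$ with $(h,\lambda)$ in a countable dense set and $s$ rational. At each stage, pass to a block sequence with $F(h,\lambda)<s$ if there is one. A diagonal sequence $Y$ then satisfies
$$F_{Y'}=F_Y=:F\qquad\text{for every block sequence }Y'\text{ of }Y.$$

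**Step 2: a special block sequence.** Let $\varphi$ be a type generated by normalized multiples of a subsequence of $Y$. Apply Theorem 2.2 with $\varphi_k=\varphi$, and use its notation.

Since $\theta=0$, Lemma 4.1 provides vectors $\zeta_k$ with successive supports and $|\Phi_{\zeta_k}|=1$, and weights $v_k$ with $\|v_k\|\le2^{-k}$, such that
$$\Phi_{\zeta_k}(h,2^k)\le(1+2^{-k})\,\Phi_{\zeta_k}(h,2^{-k})\qquad\text{for }h\ge v_k,\ \|h\|\le2^k.$$
Put $v^a=\sum_{k\ge a}v_k$. Let $a\ge2$ and let $\xi$ be a positive combination of the $\zeta_k$ with $k\ge a$. By (2.5),
$$\Phi_\xi(h,2^a)\le(1+2^{-a})\,\Phi_\xi(h+v^a,2^{1-a}),\qquad\|h\|\le2^{a-1}.\tag{5.1}$$

For any vector $\xi$, let $S^m\xi$ denote its shift by $m$ places. Shifting does not change $\Phi_\xi$. So (2.8), (2.1) and (2.4) give
$$\liminf_{m\to\infty}\widehat c_{x(S^m\xi)}(g,2\mu)\ge\Phi_\xi(g,\mu)\qquad\text{for }0\ne g\in\mathcal P,\ \mu>0.\tag{5.2}$$

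Choose $g_k\in\mathcal P$ with $\|g_k\|=1$ and $\Phi_{\zeta_k}(g_k,1)\ge\frac12$. Then $\Phi_{\zeta_k}(g_k+v_k,2^{-k})\ge\frac14$. Moreover $|c_{x(S^m\zeta_k)}|\lesssim1$, uniformly in $k$ and $m$. By (5.2) there is a $c_0>0$ such that
$$\text{for every }\lambda>0\text{ there is an }h\text{ with }\|h\|\le\tfrac32\text{ and }F(h,\lambda)\ge c_0.\tag{5.3}$$

**Step 3: improving the weight.** We claim the following.

> For every $0<\eta<1$ there is a $\lambda_0>0$ such that, whenever $0<\|h\|\le2$ and $\lambda>0$, some $v\in\mathcal P$ with $\|v\|\le\eta$ satisfies $F(h+v,\lambda)\ge(1-\eta)F(h,\lambda_0)$.

Let $\delta>0$ be small. The constants in the $O(\delta)$ terms below depend only on $t$. Choose $n$ so that the right-hand side of (2.2) is at most $1+\delta$, and put $\lambda_0=\delta/n$. Given $h$ and $\lambda$, choose $a$ so large that
$$2^{1-a}\le\delta,\qquad2^{a-1}\ge3\max\{C_\delta,t'\},\qquad n^22^{2-a}\le\lambda,\qquad\|M_{a-1}h-h\|\le\delta.$$

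Apply Step 1 to $Y'=(x(\zeta_k))_k$. We find successive positive combinations $\xi_1,\dots,\xi_n$ of the $\zeta_k$ with $k\ge a$, and weights $u_i$ with $\|u_i\|\le\lambda_0$, such that
$$|c_{x(\xi_i)}|=1,\qquad c_{x(\xi_i)}(h+u_i)\ge(1-\delta)F(h,\lambda_0).$$
Put
$$v=(M_{a-1}h-h)+\sum_{i=1}^nM_0u_i+v^a.$$
Then $v\in\mathcal P$ and $\|v\|=O(\delta)$. Applying (2.7) with $\eta=\delta$, and then (5.1), gives
$$\Phi_{\xi_i}(h+v,2^{1-a})\ge(1-O(\delta))F(h,\lambda_0).\tag{5.4}$$

Let $\xi=\frac1n\sum_i\xi_i$, and let $\xi^*=\frac1n\sum_{i=1}^n\xi^{(i)}$, where the $\xi^{(i)}$ are successive shifts of $\xi$. Thus $\xi^*$ is an average of $n^2$ disjoint copies of the vectors $\xi_i$. By (2.5), (5.4) and (5.2),
$$\liminf_{m\to\infty}\widehat c_{x(S^m\xi^*)}(h+v,\lambda)\ge(1-O(\delta))F(h,\lambda_0).\tag{5.5}$$

It remains to show that the vectors $x(S^m\xi^*)$ are almost normalized, which is the purpose of the two averages. Let $0<\|H\|\le1$. By (5.1), (2.8) and (2.3),
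$$\Phi_{\xi_i}(H,2^a)\le\|M^{\xi_i}H\|+O(\delta).$$
The maximal operators $M^{\xi_i}$ involve successive ranges of levels. So (2.5), the inequality between power means and (2.2) give $\Phi_\xi(H,2^a)\le1+O(\delta)$. By homogeneity,
$$\Phi_\xi(G,2^a)\le(1+O(\delta))\max\{\|G\|,1\},\qquad G\in\mathcal P.$$
Now apply (2.7) to each $S^m\xi^{(i)}$ and use (2.2) once more:
$$c_{x(S^m\xi^*)}(H)\le\frac1n\sum_{i=1}^nc_{x(S^m\xi^{(i)})}(H)\le\frac{1+O(\delta)}n\sum_{i=1}^n\max\{\|M^{S^m\xi^{(i)}}H\|,1\}\le1+O(\delta).$$
Thus $|c_{x(S^m\xi^*)}|\le1+O(\delta)$ for all $m$. Together with (5.5), this gives
$$F(h+v,\lambda)\ge(1-O(\delta))F(h,\lambda_0).$$
The claim follows by taking $\delta$ small.

**Step 4: iteration.** Let $\lambda_j$ be the number that Step 3 provides for $\eta_j=2^{-j-2}$, $j\ge1$. The claim remains true for smaller values of $\lambda_0$, so we may assume $\lambda_j\le\min\{2^{-j},c_0/2\}$.

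By (5.3) there is an $h_1$ with $\|h_1\|\le\frac32$ and $F(h_1,\lambda_1)\ge c_0$. It is non-zero by (2.3). Step 3 then yields $h_1\le h_2\le\cdots$ with
$$\|h_{j+1}-h_j\|\le\eta_j,\qquad F(h_{j+1},\lambda_{j+1})\ge(1-\eta_j)F(h_j,\lambda_j).$$
The limit $h$ satisfies $F(h,\lambda_j)\ge\frac34c_0$ for all $j$.

Hence there are a normalized block sequence $(y_j)$ and weights $u_j$ with $\|u_j\|\le2^{-j}$ and $c_{y_j}(h+u_j)\ge c_0/2$. The weight $w=h+\sum_ju_j$ has the required property. ∎

### The general case

**Proposition 5.2.** *Every system has a block sequence $(u_m)$ such that*
$$N\Big(\sum_m\alpha_mu_m\Big)\simeq\Big(\sum_m\alpha_m^{1/\kappa}\Big)^\kappa$$
*for all vectors $\alpha$, where $\kappa$ lies between $1$ and $1-\beta/t$.*

*Proof.* Let $\theta$ be the supremum of the exponents of all types, and put $\kappa=1-\theta\beta/t$.

**Step 1.** Let $K_j=2^jK$, where $K\ge6$ is a large constant depending only on $\theta$. For each $j$ choose a type whose exponent $\theta_j$ satisfies $K_j^{\theta-\theta_j}\le2$. Apply Lemma 4.1 to it, with $\varepsilon=2^{-j}$ and $K_j$. This gives $\zeta_j$, $v_j$ and $\Phi_j:=\Phi_{\zeta_j}$.

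Put $v=\sum_jv_j$, and call $h$ *regular* if $h\ge v$ and $\|h\|\le2$. For regular $h$ and $K_j^{-1}\le\lambda\le K_j$ we have, with absolute constants,
$$\Phi_j(h,\lambda)\simeq\lambda^\theta\Phi_j(h,1),\qquad2^{-j(1-\theta)}\lesssim\Phi_j(h,1)\le2.\tag{5.6}$$

List the $j$-th type once for each coordinate of $\zeta_j$, and apply Theorem 2.2 to the resulting sequence of types. By (2.5) we obtain a block sequence $(y_j)$ with
$$|c_{\sum\alpha_jy_j}|\simeq\sup_{\|h\|\le1,\ \|(\lambda_j)\|_{\ell^t}\le1}\Big(\sum_j\alpha_j\Phi_j(h,\lambda_j)^\beta\Big)^{1/\beta}.\tag{5.7}$$
Replacing $(h,\lambda_j)$ by $(h+v,\lambda_j+2^{-j})$ changes such a supremum by a factor of at most two. The same holds with any increasing functions, homogeneous of degree one, in place of the $\Phi_j$. We may therefore replace $\Phi_j$ in (5.7) by any such function that is uniformly equivalent to it for regular $h$ and $2^{-j}\le\lambda\le2$.

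We will also use Hölder's inequality, or its reverse form when $\beta<0$:
$$\sup_{\|(\lambda_j)\|_{\ell^t}\le1}\Big(\sum_jb_j\lambda_j^{\theta\beta}\Big)^{1/\beta}=\Big(\sum_jb_j^{1/\kappa}\Big)^{\kappa/\beta}.\tag{5.8}$$

If $\theta=1$, then (5.6) allows us to replace $\Phi_j(h,\lambda)$ by $\lambda$, and (5.8) finishes the proof. From now on we assume $\theta<1$.

**Step 2: a new system.** Define
$$c_j'(h):=\sup\{\lambda>0:\Phi_j(h,\lambda)\ge\lambda\},\qquad\sup\varnothing:=0.$$
This function is concave and homogeneous, because $\Phi_j$ is concave, increasing and homogeneous.

Let $h$ be regular and put $s=\Phi_j(h,1)^{1/(1-\theta)}$. Then $2^{-j}\lesssim s\lesssim1$. The quotient $\Phi_j(h,\lambda)/\lambda$ is non-increasing in $\lambda$, and on $[K_j^{-1},K_j]$ it is equivalent to $(s/\lambda)^{1-\theta}$. If $K$ is large enough, it follows that $c'_j(h)\simeq s$, with constants depending only on $\theta$. In particular $|c_j'|\simeq1$, and
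$$\Phi_j(h,\lambda)\simeq\lambda^\theta c_j'(h)^{1-\theta}\qquad\text{for regular }h\text{ and }2^{-j}\le\lambda\le2.$$

Put $\beta'=(1-\theta)\beta/\kappa$. This number has the sign of $\beta$. If $\beta>0$, then $\kappa\ge1-\theta$, so $\beta'\le\beta\le1$. Thus $t$, $\beta'$ and $(c_j')$ form a system, whose functional we denote by $N'$. From (5.7) and (5.8) we obtain
$$N\Big(\sum_j\alpha_jy_j\Big)\simeq N'\big((\alpha_j^{1/\kappa})_j\big)^\kappa.\tag{5.9}$$

**Step 3: all types of the new system have exponent zero.** Let a type of the new system have growth rate $\kappa'$. By Theorem 2.2 there is a normalized block sequence $(z_m)$ of the new system such that $N'(\sum_{m\in I}z_m)$ is equivalent to the model value of $|I|$ ones, uniformly over finite sets $I$. Put
$$u_m=\sum_jz_{m,j}^\kappa\,y_j.\tag{5.10}$$
By (5.9) we have $N(u_m)\simeq1$ and $N(\sum_{m\in I}u_m)\simeq N'(\sum_{m\in I}z_m)^\kappa$.

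Normalize $(u_m)$, pass to a subsequence that generates a type, and apply Theorem 2.2 again. We see that the original system has a type of growth rate $\kappa\kappa'$.

Both $\kappa$ and $\kappa'$ are at most one if $\beta>0$, and both are at least one if $\beta<0$. So $\kappa'\ne1$ would give $|1-\kappa\kappa'|>|1-\kappa|$, contradicting the definition of $\theta$. Hence $\kappa'=1$.

**Step 4.** Proposition 5.1 now provides a block sequence $(z_m)$ with $N'(\sum_m\alpha_mz_m)\simeq\sum_m\alpha_m$. Define $u_m$ by (5.10). Then (5.9) gives
$$N\Big(\sum_m\alpha_mu_m\Big)\simeq N'\Big(\sum_m\alpha_m^{1/\kappa}z_m\Big)^\kappa\simeq\Big(\sum_m\alpha_m^{1/\kappa}\Big)^\kappa.\qquad∎$$

We can now prove the main result.

**Theorem 5.3.** *Let $1<p<\infty$. Every infinite-dimensional $X\in SQ_p$ has a subspace isomorphic to $\ell^r$ for some $r$ between $p$ and $2$.*

*Proof.* We may assume $p\ne2$. Since $X$ is reflexive, it contains a normalized weakly null sequence. By Odell's theorem it therefore contains a normalized unconditional basic sequence $(e_k)$.

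Apply Propositions 1.3 and 5.2 to the closed span of $(e_k)$, and put $f_m=\sum_ku_{m,k}^{1/2}e_k$. Then
$$\Big\|\sum_ma_mf_m\Big\|_X^2\simeq N\Big(\sum_ma_m^2u_m\Big)\simeq\Big(\sum_m|a_m|^{2/\kappa}\Big)^\kappa.$$
So $(f_m)$ is equivalent to the unit vector basis of $\ell^r$ with $r=2/\kappa$. Since $1-\beta/t=2/p$, this $r$ lies between $p$ and $2$. ∎

We end with two consequences. The first applies, for example, to the $2$-convexified Tsirelson space [FJ74], although that space has type $2$ and cotype $2+\varepsilon$ for every $\varepsilon>0$.

**Corollary 5.4.** *Let $X$ be an infinite-dimensional Banach space containing no $\ell^r$ with $1<r<\infty$. Then for every $1<p<\infty$ there is a bounded operator on $L^p(0,1)$ that does not extend boundedly to $L^p(0,1;X)$.*

*Proof.* Combine Theorem 5.3 with Kwapień's theorem. ∎

**Corollary 5.5.** *Every infinite-dimensional subspace $X$ of $L^1$ has a quotient isomorphic to $\ell^r$ for some $1\le r\le2$.*

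*Proof.* If $X$ is not reflexive, it contains a complemented copy of $\ell^1$ [KP62]. Otherwise $X$ embeds in $L^p$ for some $1<p\le2$ [Ro73]. Then $X^*\in SQ_{p'}$ contains $\ell^{r'}$ for some $2\le r'<\infty$, by Theorem 5.3. The claim follows by duality. ∎
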